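\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\h}{\hbar}
\newcommand{\ot}{\otimes}
\newcommand{\AM}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\X}{\mathfrak X}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\B}{\mathsf B}
\newcommand{\Ger}{\mathrm{Ger}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Quantization of group Lie bialgebroids]{Quantization of group Lie bialgebroids and of the associated Poisson-Hopf stacks}
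\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a Lie bialgebroid over a manifold $M$, on which a discrete group $\Gamma$ acts, preserving the Lie algebroid structure and changing the cobracket by twists. We prove that these data can always be quantized. For the trivial group this is Xu's conjecture that every Lie bialgebroid is the classical limit of a quantum groupoid. We then construct a stack of Poisson algebras of functions on the dual formal Poisson groupoids, together with a deformation quantization of it. When $M$ is a point we recover the theorems of Halbout and Tang.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper is about the quantization of Lie bialgebroids with a group of symmetries, and of the stacks dual to them. Enriquez and Halbout \cite{EH1} quantized $\Gamma$ Lie bialgebras. Starting from their result, Halbout and Tang \cite{HT} built a stack of Poisson Hopf algebras on the dual formal group and quantized it. Here the Lie bialgebra is replaced by an arbitrary Lie bialgebroid, with no condition on $\Gamma$ or on its action on the base. Our results are the horizontal arrows of the diagram
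\[
\begin{array}{ccc}
\Gamma\text{ Lie bialgebroids}&\longrightarrow&\Gamma\text{ quantum groupoids}\\
\downarrow&&\quad\downarrow{\scriptstyle\rm Dr}\\
\text{stacks of formal Poisson groupoids}&\longrightarrow&\text{quantized stacks.}
\end{array}
\]

To our knowledge the upper arrow was missing even for trivial $\Gamma$. Xu \cite{X1,X2} conjectured in 1997 that every Lie bialgebroid is quantizable. The conjecture contains the theorems of Etingof--Kazhdan \cite{EK} and Kontsevich \cite{Ko}. Xu proved it for regular triangular Lie bialgebroids, and Calaque \cite{Ca} for all triangular ones. Morand \cite{Mo} found a potential obstruction to universal quantization formulas. We prove the conjecture in general; the construction involves choices, and we do not claim a universal formula.

In Section 1 we recall the definitions, and in Section 2 we state the theorems. In Section 3 we attach to a $\Gamma$ Lie bialgebroid a brace algebra which acts on a star product on $M$. This uses the formality argument of Dolgushev, Tamarkin and Tsygan \cite{DTT} and a theorem of Dolgushev and Willwacher \cite{DW} on twisting.

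In Section 4 we show that a two-sided bar construction of this brace algebra is a dg bialgebroid, and that its cohomology is the required quantum groupoid. The idea of quantizing through the bar construction of an $E_2$ algebra is due to Tamarkin \cite{T2}, for Lie bialgebras. Products on two-sided bar constructions of brace modules were studied by Safronov \cite{Sf}. The opposite passage, from Hopf algebroids to brace algebras, is treated in \cite{Ca,CCQ}.

In Section 5 we apply the Drinfeld functor, which Chemla and Gavarini \cite{CG} extended to quantum groupoids. As in \cite{EH2,HT}, the point is to make the twists admissible. A twist of a bialgebroid does not lie in an algebra, so we use a notion of admissibility that avoids its logarithm. Section 6 gives examples.

\section{$\Gamma$ Lie bialgebroids and quantum groupoids}

Let $k=\mathbb R$ or $\mathbb C$, let $R=C^\infty(M,k)$, let $\X$ be the module of vector fields and $T=\wedge_R\X$. All proofs apply unchanged when $k$ is a field of characteristic zero and $R$ is the algebra of a smooth affine variety.

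Over $k[[\h]]$, direct sums and tensor products are $\h$-adically completed, degree by degree. A bar denotes reduction modulo $\h$. Graded formulas follow the Koszul sign rule.

\subsection{$\Gamma$ Lie bialgebroids}

Let $A$ be a Lie algebroid of finite rank over $M$, with anchor $\rho$ and module of sections $L$. Then $\Lambda=\wedge_RL$ is a Gerstenhaber algebra. A Lie bialgebroid structure is a square zero derivation $\delta$ of degree $1$ of its product and bracket. There is then a unique bivector $\pi$ on $M$ with
\begin{equation}\label{pi}
\rho\circ\delta=[\pi,\rho(-)],
\end{equation}
and $\pi$ is Poisson \cite{MX,Ks}.

\begin{definition}
A $\Gamma$ Lie bialgebroid is a Lie bialgebroid $(A,\delta)$ with an action $\theta$ of $\Gamma$ by Lie algebroid automorphisms, covering any action on $M$, and a map $f:\Gamma\to\Lambda^2$, such that
\[
\theta_\gamma\delta\theta_\gamma^{-1}=\delta+[f_\gamma,-],\qquad
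f_{\gamma\gamma'}=f_\gamma+\theta_\gamma f_{\gamma'},\qquad
\delta f_\gamma+\tfrac12[f_\gamma,f_\gamma]=0 .
\]
\end{definition}

Over a point this is the definition of \cite{EH1}. We put $\delta_\gamma=\delta+[f_\gamma,-]$. Uniqueness in (\ref{pi}) gives $\rho(f_\gamma)=\gamma\pi-\pi$.

\subsection{Quantization of $\Gamma$ Lie bialgebroids}

A bialgebroid over an algebra $B$ is an algebra $U$ with a morphism $s:B\to U$ and an antimorphism $t:B\to U$ whose images commute. It is a coring $(U,\Delta,\epsilon)$ for the bimodule structure $r\cdot u\cdot r'=s(r)t(r')u$. One requires $\Delta(1)=1\ot1$, $\epsilon(1)=1$ and
\begin{gather*}
\Delta(u)(t(r)\ot1-1\ot s(r))=0,\qquad \Delta(uu')=\Delta(u)\Delta(u'),\\
\epsilon(uu')=\epsilon(u\,s(\epsilon u'))=\epsilon(u\,t(\epsilon u')).
\end{gather*}
These are the Hopf algebroids of \cite{X1,X2}, where no antipode is required. We write $bu=\Delta u-u\ot1-1\ot u$.

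The enveloping algebra $U(A)$ is a cocommutative bialgebroid over $R$, and so is $U(A)\rtimes\Gamma$, with $\Delta\gamma=\gamma\ot\gamma$. The order filtration $U(A)_{\le n}$ has associated graded $S_R(L)$ \cite{Ri}. We put $\Alt z=z-z^{21}$ and identify $X\wedge Y$ with $\Alt(X\ot Y)$.

\begin{definition}
A quantization of $(A,\delta,\theta,f)$ is a topologically free bialgebroid $\mathbf U=\bigoplus_\gamma U_\gamma$ over a deformation $R_\h$ of $R$, which reduces to $U(A)\rtimes\Gamma$ modulo $\h$. It is $\Gamma$-graded as an algebra, $s$ and $t$ take values in $U_e$, and $\Delta U_\gamma\subset U_\gamma\ot_{R_\h}U_\gamma$. For lifts $\tilde r$, $\tilde X\in U_e$, $g\in U_\gamma$ of $r\in R$, $X\in L$, $\gamma\in\Gamma$, we require
\begin{equation}\label{limit}
\begin{gathered}
\overline{\h^{-1}(s(\tilde r)-t(\tilde r))}=\delta r,\qquad
\Alt\overline{\h^{-1}b\tilde X}=\delta X,\\
\Alt\overline{\h^{-1}(\Delta g-g\ot g)}=-f_\gamma(\gamma\ot\gamma).
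\end{gathered}
\end{equation}
\end{definition}

The left sides do not depend on the lifts. For trivial $\Gamma$ this is Xu's definition \cite[Sections 3 and 4]{X1}, and $\mathbf U$ is called a quantum groupoid. Over a point it is the definition of \cite{EH1}.

\section{Stacks}

\begin{theorem}\label{thA}
Every $\Gamma$ Lie bialgebroid has a quantization, whose base $R_\h$ is a bidifferential star product on $M$. In particular, every Lie bialgebroid is quantizable.
\end{theorem}

Let $G^*_\gamma$ be the formal Poisson groupoid dual to $(A,\delta_\gamma)$. Its algebra of functions is $\cO_\gamma\simeq\widehat S_R(L)$. Let $\m$ be the ideal of the units, so that $\cO_\gamma/\m=R$ and $\m/\m^2=L$. The Campbell--Hausdorff series of the Poisson bracket defines a group law $\star$ on $\m^2$. Below, the indices $1,2,3,4$ stand for arbitrary elements $\gamma_1,\dots,\gamma_4$ of $\Gamma$.

\begin{theorem}\label{thB}
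For every $\Gamma$ Lie bialgebroid there is a stack of Poisson algebras, consisting of
\begin{itemize}
\item Poisson isomorphisms $j_{12}:\cO_1\to\cO_2$ which induce the identity of $R$ and $L$,
\item elements $u_{123}\in\m^2\subset\cO_1$,
\end{itemize}
such that $j_{13}=j_{23}\,j_{12}\exp(-\{u_{123},-\})$ and $u_{134}\star u_{123}=u_{124}\star j_{12}^{-1}(u_{234})$.
\end{theorem}

\begin{theorem}\label{thC}
The stack of Theorem \ref{thB} can be chosen to be the classical limit of a stack consisting of
\begin{itemize}
\item bialgebroids $\AM_1$ quantizing $\cO_1$, each contained in a quantum groupoid $U^{(1)}$ which quantizes $(A,\delta_{\gamma_1})$,
\item algebra isomorphisms $i_{12}:U^{(1)}\to U^{(2)}$ with $i_{12}(\AM_1)=\AM_2$, whose restrictions reduce to $j_{12}$,
\item elements $w_{123}\in\AM_1\cap\h^2U^{(1)}$ reducing to $u_{123}$,
\end{itemize}
such that the elements $v_{123}=\exp(w_{123}/\h)$ satisfy
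\begin{equation}\label{stack}
i_{13}=i_{23}\,i_{12}\Ad(v_{123}^{-1}),\qquad v_{134}\,v_{123}=v_{124}\,i_{12}^{-1}(v_{234}).
\end{equation}
The coproducts are related by counital twists $J_{12}\equiv1\ot1$ of $U^{(1)}$:
\begin{equation}\label{twists}
\begin{gathered}
(\Delta\ot\id)(J_{12})(J_{12}\ot1)=(\id\ot\Delta)(J_{12})(1\ot J_{12}),\\
\Delta(x)J_{12}=J_{12}\,(i_{12}^{-1})^{\ot2}\Delta(i_{12}x),\\
J_{13}(v_{123}\ot v_{123})=\Delta(v_{123})J_{12}\,(i_{12}^{-1})^{\ot2}(J_{23}).
\end{gathered}
\end{equation}
All these data are invariant under left translation of the indices by $\Gamma$.
\end{theorem}

When $M$ is a point, Theorems \ref{thB} and \ref{thC} give Theorems 2.2 and 2.3 of \cite{HT}.

\section{A brace algebra acting on a star product}

\subsection{Notations}

All operads are nonunital. A $\Ger_\infty$ structure on $G$ is a differential on the cofree Gerstenhaber coalgebra $\B G$. The elements of $\B G$ are symmetric products of \emph{words}, that is, of tensors in $G[1]$ taken modulo shuffles. The component $m_{p_1,\dots,p_n}$ of the differential takes $n$ words of lengths $p_i$ to $G$, and has degree $3-n-\sum p_i$. An $\infty$-morphism is a morphism of dg coalgebras $\B G\to\B G'$. We identify it with its projection $\B G\to G'$.

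Let $\Br$ be the braces operad \cite{KS,DW}. It is generated by braces and $A_\infty$ products, and $\Br(n)$ lies in degrees $1-n,\dots,0$. For a $\Br$-algebra $C$, the tensor coalgebra $T^c(C[1])$ is a dg bialgebra \cite{GV,CV}, with product
\begin{equation}\label{prod}
[c_1|\cdots|c_p]\cdot[y_1|\cdots|y_q]=\sum\pm[y_1|\cdots|c_1\{y_i,\dots\}|\cdots|c_p\{y_j,\dots\}|\cdots|y_q].
\end{equation}
Our signs are $d[c]=[dc]$, and $d[c|c']=(-1)^{|c|}[cc']$ for cocycles $c,c'$. The polydifferential operators on $M$ form a $\Br$-algebra $\cD$, with $\cD^0=R$, $H^1(\cD)=\X$ and $d=[\mu,-]$, where $\mu$ is the product of $R$.

Maurer--Cartan elements will always have degree $2$ and be divisible by $\h$. If $\omega$ is one in a $\Br$-algebra $C$, the twisted algebra $C^\omega$ has the same braces, and $[[\omega],-]$ is added to the differential of $T^c(C[1])$. If $a$ is one in a $\Ger_\infty$-algebra $G$, then $\B G^a$ has differential $e^{-a}de^a$. An $\infty$-morphism $\varphi:\B G\to G'$ gives the Maurer--Cartan element $a'=\varphi(e^a-1)$ and the $\infty$-morphism
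\begin{equation}\label{twmor}
G^a\rightsquigarrow G'^{a'},\qquad x\mapsto\varphi(e^ax);
\end{equation}
see \cite[Section 6.2]{CV}. Twisting by $a$ and then by $a''$ is twisting by $a+a''$.

\begin{theorem}[\cite{T1,KS} and {\cite[Theorem 1.1]{DW}}]\label{DW}
There is a quasi-isomorphism of operads $\Ger_\infty\to\Br$ which induces the identity of $\Ger$ and is compatible with twisting: for a $\Br$-algebra $C$ and a Maurer--Cartan element $\omega$, the $\Ger_\infty$-algebra underlying $C^\omega$ is the twist by $\omega$ of the one underlying $C$.
\end{theorem}

We fix such a morphism. For degree reasons, the $L_\infty$ part of the resulting structure on $C$ is its usual dg Lie structure.

Let $P$ be one of $\Ger_\infty,\Ger,\Br$, and let $\Xi$ be a conilpotent dg Gerstenhaber coalgebra. The cobar construction $\Omega_P\Xi$ is free as a graded $P$-algebra. Morphisms $\Omega_P\Xi\to C$ correspond to morphisms $\Xi\to\B C$ \cite[Chapter 11]{LV}. Replacing $P$ by a quasi-isomorphic operad does not change the cohomology of $\Omega_P\Xi$, as one sees by filtering. The universal $\infty$-morphism $\iota:G\rightsquigarrow\Omega_\Br\B G$ is a quasi-isomorphism. Indeed, filtering by the number of letters reduces this to the acyclicity of the Koszul complex of $\Ger$.

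\subsection{A natural form of formality}

The next statement and its method come from \cite{DTT}. We include the proof, because we need naturality and the smooth case.

\begin{proposition}\label{W}
There are a $\Ger_\infty$-algebra $W$ and strict morphisms $p:W\to T$ and $\Phi:W\to\cD$, all equivariant under the diffeomorphisms of $M$, with the following properties. The map $p$ is a surjective quasi-isomorphism, and $H(\Phi)H(p)^{-1}$ is the identity on $R$ and on $\X$.
\end{proposition}

\begin{proof}
Let $\Xi\subset\B T$ be spanned by products of words whose letters are functions, except for at most one vector field in each word. It is a dg subcoalgebra. It is also a graded subcoalgebra of $\B\cD$.

\emph{Step 1: the two differentials agree on $\Xi$.} On functions and vector fields, the unary and binary operations of $\cD$ and $T$ agree. On $\Xi$, the value of $m_{p_1,\dots,p_n}$ has degree at most $3-\sum p_i$, and $m_{1,1,1}=0$. So we only have to show that $m_3(X,r,r')$ and $m_{1,2}(X;Y,r)$ vanish. They are built from braces and cup products, so
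\[
m_3(X,r,r')=\kappa_1X(r)r'+\kappa_2rX(r'),\qquad m_{1,2}(X;Y,r)=\kappa_3XY(r)+\kappa_4YX(r).
\]
The constants are independent of $M$, and we compute them on affine space. The $A_\infty$ relation on $(X,r,r',r'')$ reads
\[
m_3(X,r,r')r''\pm m_3(rX,r',r'')\pm m_3(X,rr',r'')\pm m_3(X,r,r'r'')=0.
\]
The coefficient of $X(r)r'r''$ is a sum of three terms $\pm\kappa_1$. That of $rr'X(r'')$ is a sum of three terms $\pm\kappa_2$. Hence $\kappa_1=\kappa_2=0$. The relation on the two words $(X)$ and $(Y,r,r')$ then reads
\[
m_{1,2}(X;rY,r')\pm m_{1,2}(X;Y,rr')\pm m_{1,2}(X;Y,r)r'=0.
\]
Take coordinate functions $r=x$, $r'=y$. The choice $(X,Y)=(\partial_y,\partial_x)$ gives $\kappa_3+\kappa_4=0$. The choice $(\partial_x,\partial_y)$ then gives $\kappa_3=0$.

Thus $W=\Omega_{\Ger_\infty}\Xi$ maps naturally to $T$ and to $\cD$. Both maps are the identity on one-letter words, and $p$ is onto.

\emph{Step 2: $\Omega_\Ger\Xi\to T$ is a quasi-isomorphism.} Filter the source by the number of vector fields, and $T$ by degree. Passing to the associated graded replaces the bracket of $T$ by zero, so we assume that it is zero.

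Let $\mathfrak c_i$, for $i=0,1$, be the span of the words with $i$ vector fields. Our map factors through the commutative cobar construction $S^{\ge1}(\mathfrak c_0\oplus\mathfrak c_1)$. The first factor kills all brackets and all products of several words in $\Xi$. It is a quasi-isomorphism: after filtering by the number of letters and then by the number of words, only the Koszul differential of $\mathrm{Lie}\circ\mathrm{coCom}$ remains.

Now $P=S(\mathfrak c_0)$ and $Q=P\ot\mathfrak c_1$ are the parts of weight $0$ and $1$ of the bar-cobar resolution of the commutative algebra $T$, with a unit adjoined. Hence $H(P)=k\times R$ and $H(Q)=\X[-1]$. The $P$-module $Q$ is semifree, and $\X$ is projective over $k\times R$. So the part of weight $q\geq1$, which is $S^q_P(Q)$, has cohomology $\wedge^q_R\X[-q]$.
\end{proof}

\subsection{Lifts of the Poisson structure and of the twists}

\begin{proposition}\label{C}
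There exist a Maurer--Cartan element $\beta\in\cD[[\h]]$, a topologically free $\Br$-algebra $C$, a morphism $\phi:C\to\cD[[\h]]^\beta$, Maurer--Cartan elements $\omega_\gamma\in C$ and morphisms $\Theta_\gamma:C\to C^{\omega_\gamma}$ such that:
\begin{enumerate}
\item $H(\bar C)=\Lambda$ as a Gerstenhaber algebra, and the Bockstein operator of $C$ is $\delta$. The map $\Theta_\gamma$ induces $\theta_\gamma$, the cocycle $\overline{\omega_\gamma/\h}$ represents $f_\gamma$, and $\phi$ induces $\rho$ in degrees $0$ and $1$.
\item $\Theta_e=\id$, $\Theta_\gamma\Theta_{\gamma'}=\Theta_{\gamma\gamma'}$ and $\omega_{\gamma\gamma'}=\omega_\gamma+\Theta_\gamma\omega_{\gamma'}$.
\item $\phi\Theta_\gamma=\gamma\phi$ and $\phi(\omega_\gamma)=\gamma\beta-\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of $p$ is acyclic, so $\h\pi$ lifts order by order to a Maurer--Cartan element $\tilde\pi\in W[[\h]]$. Put $\beta=\Phi(\tilde\pi)$. By (\ref{pi}) we can form the fibre product of strict morphisms
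\[
G=(\Lambda[[\h]],\h\delta)\times_{T[[\h]]^{\h\pi}}W[[\h]]^{\tilde\pi}.
\]
Its first projection is a quasi-isomorphism modulo $\h$. By Theorem \ref{DW}, its second projection followed by $\Phi$ is a strict morphism $\psi:G\to\cD[[\h]]^\beta$.

The group $\Gamma$ acts on the graded module $G=(\Lambda\times_TW)[[\h]]$. Since $\rho(f_\gamma)=\gamma\pi-\pi$, the pair
\[
a_\gamma=(\h f_\gamma,\ \gamma\tilde\pi-\tilde\pi)
\]
lies in $G$. Componentwise one sees that $a_\gamma$ is a Maurer--Cartan element, that $a_{\gamma\gamma'}=a_\gamma+\gamma a_{\gamma'}$, and that $\gamma$ is a strict isomorphism $G\to G^{a_\gamma}$.

Let $C=\Omega_\Br\B G$, let $\phi$ be the morphism defined by $\psi$, and put $\omega_\gamma=\iota(e^{a_\gamma}-1)$. By (\ref{twmor}) and Theorem \ref{DW}, there is a unique morphism of $\Br$-algebras $\Theta_\gamma:C\to C^{\omega_\gamma}$ with
\[
\Theta_\gamma\iota(x)=\iota(e^{a_\gamma}\gamma x)\qquad(x\in\B G).
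\]
Property (1) follows from the quasi-isomorphisms $(\Lambda[[\h]],\h\delta)\leftarrow G\to C$ and Proposition \ref{W}.

We have $\Theta_\gamma\omega_{\gamma'}=\iota(e^{a_{\gamma\gamma'}}-e^{a_\gamma})=\omega_{\gamma\gamma'}-\omega_\gamma$. So $\Theta_\gamma\Theta_{\gamma'}$ and $\Theta_{\gamma\gamma'}$ are both morphisms $C\to C^{\omega_{\gamma\gamma'}}$. They agree on generators, which proves (2).

Finally $\phi\iota$ is the projection $\B G\to G$ followed by $\psi$. Hence $\phi(\omega_\gamma)=\psi(a_\gamma)=\gamma\beta-\beta$. So $\phi\Theta_\gamma$ and $\gamma\phi$ are both morphisms $C\to\cD[[\h]]^{\gamma\beta}$, and they also agree on generators.
\end{proof}

\section{Quantization of $\Gamma$ Lie bialgebroids}

We put $R_\h=(R[[\h]],\mu+\beta)$. Being a deformation of a unital algebra, it has a unit $1_R$. Let $R^+_\h=k[[\h]]\times R_\h$ and $R^+=k\times R$ be the algebras obtained by adjoining a new unit.

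\subsection{A dg bialgebroid}

The maps $\Theta_\gamma$ preserve the braces, so they act on the graded bialgebra $T^c(C[1])$. Set
\[
H=T^c(C[1])\rtimes\Gamma,\qquad\Delta\gamma=\gamma\ot\gamma,\qquad d\gamma=-[\omega_\gamma]\gamma .
\]
This is a dg bialgebra. Indeed, the differential respects the relation $\gamma h=\Theta_\gamma(h)\gamma$ because $\Theta_\gamma d=(d+[[\omega_\gamma],-])\Theta_\gamma$. It respects the group law by Proposition \ref{C}(2). Its square is zero by the Maurer--Cartan equation. It is a coderivation because $[\omega_\gamma]$ is primitive.

Let $K=T^c(R_\h[1])$ be the bar construction of $R_\h$, with empty word $\varnothing$ and augmentation ideal $K_{>0}$. It is the quotient of $T^c(\cD[[\h]]^\beta[1])$ by the span of the words with a letter of positive degree. By (\ref{prod}) this span is a left ideal. Through $\phi$, therefore, $K$ is a dg module coalgebra over $T^c(C[1])$, and its differential is the action of $[\mu+\beta]$. By Proposition \ref{C}(3), the natural action of $\Gamma$ extends this to a dg $H$-module coalgebra structure.

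Let $\hat S$ be the unreduced cobar construction of $K$. It is the free algebra on the image of a degree $1$ map $\hat\tau:K\to\hat S$, with $d\hat\tau+\hat\tau d+\hat\tau*\hat\tau=0$. It is a dg $H$-module algebra, with $h\cdot\hat\tau(x)=(-1)^{|h|}\hat\tau(hx)$. The element $\xi=\hat\tau(\varnothing)$ satisfies $d\xi+\xi^2=0$.

Let $S\subset\hat S$ be generated by $\hat\tau(K_{>0})$. It is stable under $H$ and under $d_\xi=d+[\xi,-]$, and $(S,d_\xi)$ is the usual reduced cobar construction. Thus $H^*(S)=R_\h^+$, where $\hat\tau[r]$ represents $r$.

To a module algebra over a bialgebra one attaches the Connes--Moscovici bialgebroid; see \cite{PV,Sa}. For $\hat S$ it is $\hat\cU=\hat S\ot\hat S\ot H$, spanned by the products $s(a)t(a')h$, with
\begin{gather*}
h\,s(a)=\sum\pm s(h_{(1)}a)h_{(2)},\qquad h\,t(a)=\sum\pm t(h_{(2)}a)h_{(1)},\\
\Delta(s(a)t(a')h)=\sum\pm s(a)h_{(1)}\ot t(a')h_{(2)},\qquad\epsilon(s(a)t(a')h)=aa'\epsilon(h).
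\end{gather*}
It is a dg bialgebroid over $(\hat S,d)$. Let $\cU=S\ot S\ot H\subset\hat\cU$, and define
\[
\eta=s(\xi)-t(\xi),\qquad D=d+[\eta,-],\qquad\tau(h)=\hat\tau(h\varnothing-\epsilon(h)\varnothing)\in S .
\]

\begin{lemma}
$(\cU,D)$ is a dg bialgebroid over $(S,d_\xi)$. For $h\in H$,
\begin{equation}\label{D}
Dh=dh-\sum s(\tau h_{(1)})h_{(2)}+\sum(-1)^{|h_{(1)}||h_{(2)}|}t(\tau h_{(2)})h_{(1)} .
\end{equation}
\end{lemma}

\begin{proof}
We have $t(\xi)^2=-t(\xi^2)$ and $[s\xi,t\xi]=0$. So $d\eta+\eta^2=0$, and $D^2=0$. Also $Ds=sd_\xi$ and $Dt=td_\xi$. From $\epsilon(\eta u)=[\xi,\epsilon u]$ and $\epsilon(u\eta)=0$ we get $\epsilon D=d_\xi\epsilon$.

The elements $\eta\ot1+1\ot\eta$ and $s\xi\ot1-1\ot t\xi$ differ by $t\xi\ot1-1\ot s\xi$. The second of them represents $\Delta\eta$. The difference annihilates $\Delta u$ on both sides. Hence $\Delta D=(D\ot1+1\ot D)\Delta$, and $(\hat\cU,D)$ is a dg bialgebroid over $(\hat S,d_\xi)$.

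The commutation rules give (\ref{D}), so $\cU$ is stable under $D$. It inherits the axioms, since its tensor powers over $S$ embed in those of $\hat\cU$ over $\hat S$.
\end{proof}

The element $\tau[c]$ is $\hat\tau[\phi c]$ if $|c|=0$, and is zero otherwise. More generally, $\tau$ kills every word with a letter of nonzero degree. In particular
\begin{equation}\label{D1}
D[c]=[dc]-s(\tau[c])+t(\tau[c]),\qquad D\gamma=-[\omega_\gamma]\gamma .
\end{equation}

\subsection{Its cohomology}

\begin{lemma}\label{H0}
The cohomology of $\bar\cU$ lies in degree $0$. With its product and the maps induced by $s,t,\Delta,\epsilon$, it is $(k\times U(A))\rtimes\Gamma$.
\end{lemma}

\begin{proof}
Modulo $\h$ the elements $\gamma$ are cocycles, so we may work in the component of $e\in\Gamma$. Filter it by the length of words in $H$. This filtration is increasing, exhaustive, bounded below and multiplicative.

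By (\ref{D}), the page $E_1$ is the two-sided bar complex $\bigoplus_nR^+\ot\Lambda[1]^{\ot n}\ot R^+$, where $\Lambda$ acts through its projection to $R$. Hence
\[
E_2=k\times\operatorname{Tor}^\Lambda(R,R)=k\times S_R(L).
\]
The second equality is the Koszul computation for the exterior algebra of a projective module. The monomial $X_1\cdots X_n$ is represented by the shuffle product of the $[X_i]$. It has total degree $0$, so the spectral sequence degenerates. The lowest step of the filtration on $H^0$ is $R^+$, and $s=t$ in cohomology.

For $X\in L$, choose a cocycle $x\in\bar C^1$ representing it. By (\ref{D1}), $[x]$ is a primitive cocycle. Its class $\jmath(X)$ does not depend on $x$, by (\ref{D1}) and $s=t$. Formula (\ref{prod}) gives
\[
[\jmath X,\jmath Y]=\jmath[X,Y],\qquad[\jmath X,s(r)]=s(\rho(X)r).
\]
The classes $\jmath(rX)$ and $s(r)\jmath(X)$ have the same symbol, so their difference lies in $s(R^+)$. It is killed by $\epsilon$, hence is zero.

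We obtain an algebra morphism $k\times U(A)\to H^0$, compatible with $\Delta$, $\epsilon$ and $\Gamma$. The leading term of $[x_1]\cdots[x_n]$ is the shuffle product. So this morphism is an isomorphism on the associated graded.
\end{proof}

The same filtration shows that $\bar\cU$ is homotopically flat over $\bar S$, through $s$ and through $t$. Its cohomology is projective over $R^+$. The K\"unneth spectral sequence therefore identifies $H^*(\bar\cU^{\ot_{\bar S}n})$ with $H^0(\bar\cU)^{\ot_{R^+}n}$. This is the identification used for $\Delta$ in the lemma.

Consider a complex of topologically free modules whose reduction has cohomology only in degree $0$. By perturbing a contraction of the reduction, one sees that its own cohomology lies in degree $0$, is topologically free, and lifts that of the reduction. This applies to all $\cU^{\ot_Sn}$. So $\mathbf U^+=H^0(\cU)$ is a topologically free deformation of $(k\times U(A))\rtimes\Gamma$. The maps
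\[
(\mathbf U^+)^{\ot_{R^+_\h}n}\to H^0(\cU^{\ot_Sn})
\]
are bijective, since they are so modulo $\h$. The bialgebroid axioms therefore descend to $\mathbf U^+$. For the two axioms on products, note that a cocycle $u$ acts on $\cU\ot_S\cU$ through $\Delta u$ by a chain map. This map commutes with right multiplication by $\cU\ot\cU$.

The idempotents $s(1_R)$ and $t(1_R)$ commute and agree modulo $\h$, so they are equal. Call this idempotent $q$. It is central, because the direct summands $q\mathbf U^+(1-q)$ and $(1-q)\mathbf U^+q$ vanish modulo $\h$. Thus
\[
\mathbf U=q\mathbf U^+
\]
is a $\Gamma$-graded bialgebroid over $R_\h$ which deforms $U(A)\rtimes\Gamma$.

\subsection{Proof of Theorem \ref{thA}}

It remains to check (\ref{limit}).

\begin{lemma}\label{alt}
Let $y\in\bar C^2$ be a cocycle representing $Y\in\Lambda^2$. Let $z$ be an element of degree $0$ in the $e$-component of $\bar\cU$ with $Dz=-[y]$. Then $bz$ is a cocycle, and $\Alt$ of its class is $Y$.
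\end{lemma}

\begin{proof}
The element $bz$ is a cocycle because $[y]$ is primitive. Adding a cocycle to $z$ changes the class of $bz$ by a symmetric tensor, since $U(A)$ is cocommutative. So it is enough to treat one $z$. Write $y=\sum x_ix_i'+dc$, where $x_i,x'_i$ are cocycles of degree $1$ and $Y=\sum X_i\wedge X_i'$. By (\ref{D}) we may take $z=\sum[x_i|x_i']-[c]$. Then $bz=\sum[x_i]\ot[x_i']$.
\end{proof}

Let $r\in R$, and lift a cocycle representing it to $c\in C^0$. Then $dc=\h y$, where $y$ is a cocycle and $\bar y$ represents $\delta r$. By (\ref{D1}), $s(\phi c)-t(\phi c)$ is the class of $\h[y]$. This is the first equality of (\ref{limit}).

Let $X\in L$, and lift a cocycle representing it to $x\in C^1$. Then $dx=\h y$, where $\bar y$ represents $\delta X$. Since $H^1(\cU)=0$, there is $z$ with $Dz=-[y]$. The cocycle $\tilde X=[x]+\h z$ lifts $X$, and $b\tilde X=\h\,bz$. Lemma \ref{alt} gives the second equality.

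Finally, lift $\gamma$ to a cocycle $g=(1-\h z)\gamma$. By (\ref{D1}), $D\bar z=-[\overline{\omega_\gamma/\h}]$. Moreover $\Delta g-g\ot g\equiv-\h\,(bz)(\gamma\ot\gamma)$ modulo $\h^2$. Lemma \ref{alt} gives the third equality. \qed

\section{Quantization of the stack}

In this section $\mathbf U$ is any quantization of $(A,\delta,\theta,f)$, and $U=U_e$.

The dual $\operatorname{Hom}_R(U(A),R)$ is a complete commutative algebra with associated graded $S_R(L^*)$. We choose a splitting, which identifies it with $\widehat S_R(L^*)$. Dually, elements of $U(A)^{\ot_Rn}$ become fibrewise polynomial functions of $n$ variables in $A^*$. Order becomes degree, and $\Delta u(x,y)=u(x+y)$.

Finitely generated projective $R$-modules lift to $R_\h$. Hence $U$ and its tensor powers over $R_\h$ are completed sums of finitely generated projective right $R_\h$-modules, and all linear forms on their reductions lift.

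\subsection{The Drinfeld functor}

We follow the approach of \cite{Dr,CG}, and prove the properties that we need. A right linear form $\lambda:U\to R_\h$ defines an operator
\[
\partial_\lambda u=(\lambda\ot1)\Delta u=\sum s(\lambda u_{(1)})u_{(2)} .
\]
These operators form an algebra $\cJ$, which deforms $\widehat S_R(L^*)$ and contains left multiplication by $s(R_\h)$. We pair it with $U$ by $\langle\partial_\lambda,u\rangle=\lambda(u)=\epsilon(\partial_\lambda u)$.

Let $I$ be the left ideal of operators which kill $1$, and let $\n=I+\h\cJ$. This is the preimage of the augmentation ideal. Since $[I,I]\subset I\cap\h\cJ=\h I$, we have $[\n,\n]\subset\h\n$. Define
\[
\AM=\{x\in U:\ \n^mx\subset\h^mU\text{ for all }m\}.
\]
This is a closed $\cJ$-module, and it is the largest submodule $P\subset U$ with $\n P\subset\h P$. Let $\cN\subset U\ot U$ be the closed span of the $u\ot x$ with $x\in\AM$. Let $N$ be its image in $U\ot_{R_\h}U$.

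\begin{proposition}\label{A}
\begin{enumerate}
\item The reductions of the elements of $\h^{-n}(\AM\cap\h^nU)$ form $U(A)_{\le n}$.
\item For $x\in\AM$, the element $\Delta x$ has a representative in $1\ot x+\h\cN$.
\item $\AM$ is a subalgebra containing $s(R_\h)$ and $t(R_\h)$, and $[\AM,\AM]\subset\h\AM$.
\item $\AM$ is a topological bialgebroid quantizing $\cO_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose projective left $R_\h$-submodules $E_j\subset\n^j$ which lift $S^j(L^*)$, with $E_0=s(R_\h)$. As $[\n,\n]\subset\h\n$ and $[\cJ,\cJ]\subset\h\cJ$, multiplication induces a surjection from $S^m_R(L^*)$ to $\n^m/(\n^{m+1}+\h\n^{m-1})$. Reduction modulo $\h$ provides a left inverse. Hence
\begin{equation}\label{n}
\n^m=E_m+\n^{m+1}+\h\n^{m-1}.
\end{equation}
Modulo $\h$ the ideal $\n$ lowers the order, and its powers are finitely generated left ideals. So $\n^mx\to0$ for every $x\in U$. The pairing thus gives a map $U\to\bigoplus_jV_j$, where $V_j$ is the dual of $E_j$. It is bijective, since it is so modulo $\h$. We claim that
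\begin{equation}\label{V}
\AM=\prod_j\h^jV_j .
\end{equation}
One inclusion is clear. For the other, take $x$ in the right side, and let $\nu_m$ be the $\h$-adic valuation of $\langle\n^m,x\rangle$. This sequence is nondecreasing and tends to infinity. By (\ref{n}),
\[
\nu_l\ge\min(l,\nu_{l+1},\nu_{l-1}+1).
\]
Suppose that $m$ is minimal with $\nu_m<m$. The largest $l$ with $\nu_l<m$ then violates this inequality. So $\nu_m\ge m$ for all $m$. As $\cJ\n^m=\n^m$, this means that $x\in\AM$. This proves (\ref{V}), and hence (1).

Choose finite dual generating families $e_{j\alpha}\in V_j$ and $\partial_{j\alpha}=\partial_{\lambda_{j\alpha}}\in E_j$. For $j=0$ take the single pair $(e_0,\id)$, so that $\bar e_0=1$. Every $z\in U\ot_{R_\h}U$ has the representative
\begin{equation}\label{rep}
\sum_{j,\alpha}e_{j\alpha}\ot(\lambda_{j\alpha}\ot1)z .
\end{equation}
For $z=\Delta x$ with $x\in\AM$, it equals $\sum\h^je_{j\alpha}\ot\h^{-j}\partial_{j\alpha}x$, and both factors lie in $\AM$. This proves (2), and shows that $\Delta$ maps $\AM$ to its completed tensor square.

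We have $\n\,s(R_\h)\subset\h s(R_\h)$, and $\cJ$ commutes with left multiplication by $t(R_\h)$. So $\AM$ contains the images of $s$ and $t$. Let $P$ be the closed span of $\AM\AM$. By (2), $\n P\subset\h P$, so $P\subset\AM$. Now let $P$ be the closed span of $\h\AM$ and $s(R_\h)[\AM,\AM]$. Again (2) gives $\n P\subset\h P$. By (1) with $n=0$, we have $P\subset\h U$. So $\h^{-1}P\subset\AM$, which proves (3).

Filter the Poisson algebra $\AM/\h\AM$ by the images of $\AM\cap\h^nU$. It is complete, and by (1) its associated graded is $S_R(L)$. With the maps induced by $s,t,\Delta,\epsilon$, it is therefore the algebra of a formal Poisson groupoid. The class of $X\in L=\m/\m^2$ is represented by $\h\tilde X$, with $\tilde X\in V_1$. So the Poisson bracket linearizes to the Lie algebroid structure of $A$. By (\ref{limit}), $s-t$ and the skew part of $\Delta$ linearize to $\delta$. The groupoid is thus $G^*_e$, as in the duality principle of \cite{CG}.
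\end{proof}

By (\ref{rep}), $N$ consists of the $z$ with $(\lambda\ot1)z\in\AM$ for all $\lambda$. In particular $N$ is closed. By Proposition \ref{A}(1), for $0\le l\le n$,
\begin{equation}\label{lead}
\h^nz\in\h^lN\ \text{ modulo }\h^{n+1}\iff\bar z\in U(A)\ot_RU(A)_{\le n-l}.
\end{equation}

\subsection{Admissible lifts of the elements of $\Gamma$}

A lift $g\in U_\gamma$ of $\gamma$ is invertible. So $\Delta g=J_g(g\ot g)$ for a unique $J_g\in U\ot_{R_\h}U$, and $\bar J_g=1\ot1$. Coassociativity says that $\mathcal E(J_g)=0$, where
\[
\mathcal E(J)=(\Delta\ot\id)(J)(J\ot1)-(\id\ot\Delta)(J)(1\ot J).
\]
For $n\ge1$ and $u\in U$ we have
\begin{equation}\label{gauge}
J_{(1+\h^nu)g}\equiv J_g+\h^nbu\pmod{\h^{n+1}}.
\end{equation}

\begin{definition}
The lift $g$ is admissible if $J_g\in N$.
\end{definition}

\begin{proposition}\label{exist}
Every $\gamma\in\Gamma$ has an admissible lift $g$ with $\epsilon(g)=1$.
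\end{proposition}

\begin{proof}
Suppose that $J_g=J'+\h^n\alpha$, with $J'\in N$ and $n\ge1$. This holds for $n=1$ and any lift. Then $\mathcal E(J')\equiv-\h^nb\bar\alpha$ modulo $\h^{n+1}$, where
\[
b\bar\alpha(x,y,z)=\bar\alpha(x+y,z)+\bar\alpha(x,y)-\bar\alpha(x,y+z)-\bar\alpha(y,z).
\]
Write $J'=\sum u_i\ot p_i$ with $p_i\in\AM$, and let $\zeta$ be a right linear form on $U\ot_{R_\h}U$. By Proposition \ref{A}(2), $(\zeta\ot1)\mathcal E(J')$ lies in $\AM$. Modulo $\h\AM$ it equals
\[
\sum_is(\zeta(\Delta u_i))p_i-\sum_{i,j}s(\zeta(u_i\ot u_j))p_ip_j .
\]
If $\bar\zeta$ is skew, this expression lies in $\h\AM$, because $U(A)$ is cocommutative and $\AM/\h\AM$ is commutative. By Proposition \ref{A}(1), it follows that $b\bar\alpha$ has degree at most $n$ in $z$, and that its part skew in $x,y$ has degree at most $n-1$ in $z$.

Suppose that $\bar\alpha$ has degree $m>n$ in its second variable, with top part $\alpha_m$. The terms of $b\bar\alpha$ of degree $m$ in $z$ vanish, so $\alpha_m$ is linear in its first variable. The skew terms of degree $m-1\ge1$ in $z$ vanish too. So the derivative of $\alpha_m(x,z)$ with respect to $z$ in the direction $y$ is symmetric in $x,y$. Thus $\alpha_m$ is a closed $1$-form on each fibre. It is the differential of the polynomial $u(z)=\alpha_m(z,z)/(m+1)$.

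Replacing $\bar\alpha$ by $\bar\alpha-bu$ lowers $m$ and does not change $b\bar\alpha$. After finitely many steps we find $u\in U$ with $\bar\alpha-b\bar u\in U(A)\ot_RU(A)_{\le n}$. By (\ref{gauge}) and (\ref{lead}), the lift $(1-\h^nu)g$ satisfies our assumption with $n+1$ in place of $n$.

These corrections converge to an admissible lift $g$. The lift $s(\epsilon g)^{-1}g$ is again admissible, because $s(R_\h)\subset\AM$, and it has counit $1$.
\end{proof}

\begin{lemma}\label{normal}
If $g$ is admissible, then $g\AM g^{-1}=\AM$. Products of admissible lifts are admissible.
\end{lemma}

\begin{proof}
Suppose that $g\AM g^{-1}\subset\AM+\h^nU$. This holds for $n=1$, by Proposition \ref{A}(1). Take $x\in\AM$, and write $y=gxg^{-1}=y'+\h^nu$ with $y'\in\AM$. From $\Delta(y)\Delta(g)=\Delta(g)\Delta(x)$ and Proposition \ref{A}(2) we get
\[
\Delta(y)J_g\in J_g(1\ot y)+\h N\pmod{\h^{n+1}}.
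\]
On the other hand $\Delta(y')J_g\in J_g(1\ot y')+\h N$, since $[1\ot y',\cN]\subset\h\cN$. Subtracting and using (\ref{lead}), we see that $\bar u(x+z)-\bar u(z)$ has degree at most $n-1$ in $z$. So $\bar u$ has degree at most $n$, and $y\in\AM+\h^{n+1}U$.

By induction $g\AM g^{-1}\subset\AM$. Equality holds because $\Ad(g)$ induces the bijections $\theta_\gamma$ on the graded pieces $U(A)_{\le n}$ of $\AM$. The last assertion follows from $J_{gg'}=J_g\Ad(g)^{\ot2}(J_{g'})$.
\end{proof}

\begin{proposition}\label{log}
If $g,g'$ are admissible lifts of the same element, then $g'g^{-1}=\exp(w/\h)$ with $w\in\AM\cap\h^2U$.
\end{proposition}

\begin{proof}
By Proposition \ref{A}(3), $\mathfrak a=\h^{-1}\AM\cap\h U$ is a closed Lie subalgebra of $\h U$. So $\exp\mathfrak a$ is a closed group.

Its elements are admissible. Indeed, let $y\in\mathfrak a$. By Proposition \ref{A}(2) and (\ref{rep}), $\Delta y$ has a representative $1\ot y+z$, with $z\in\cN$ and $\bar z=0$. The operator $[1\ot y,-]$ preserves the algebra $\cN$. Hence $e^{1\ot y+z}e^{-1\ot y}\in\cN$, by the Campbell--Hausdorff formula, and so $J_{e^y}\in N$.

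Now suppose that $g'=(1+\h^nu)g$ with $n\ge1$. By (\ref{gauge}) and (\ref{lead}), $b\bar u$ has degree at most $n$ in its second variable. So $\bar u$ has degree at most $n+1$. By Proposition \ref{A}(1), there is $y\in\mathfrak a$ with $y\equiv\h^nu$ modulo $\h^{n+1}$. The lift $e^yg$ is admissible by Lemma \ref{normal}, and it agrees with $g'$ modulo $\h^{n+1}$. Iterating gives $g'g^{-1}\in\exp\mathfrak a$.
\end{proof}

\subsection{Proof of Theorems \ref{thB} and \ref{thC}}

Take $\mathbf U$ from Theorem \ref{thA} and lifts $g_\gamma$ from Proposition \ref{exist}. For each $\gamma_1$, let $\AM_1\subset U^{(1)}$ be a copy of $\AM\subset U$. Transport their classical limits by the isomorphism $\theta_{\gamma_1}:(A,\delta)\to(A,\delta_{\gamma_1})$. By Proposition \ref{A}(4), $\AM_1$ quantizes $\cO_1$. Put
\[
g_{12}=g_{\gamma_1^{-1}\gamma_2},\qquad i_{12}=\Ad(g_{12}^{-1}),\qquad J_{12}=J_{g_{12}},\qquad v_{123}=g_{13}\,g_{23}^{-1}g_{12}^{-1}.
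\]
These data are invariant under left translation.

By Lemma \ref{normal}, $i_{12}(\AM_1)=\AM_2$. Both $g_{13}$ and $g_{12}g_{23}$ are admissible lifts of $\gamma_1^{-1}\gamma_3$. So Proposition \ref{log} gives $v_{123}=\exp(w_{123}/\h)$, with $w_{123}\in\AM\cap\h^2U$.

The first relation of (\ref{stack}) restates the definition of $v_{123}$. Both sides of the second equal $g_{14}g_{34}^{-1}g_{23}^{-1}g_{12}^{-1}$. The first relation of (\ref{twists}) is $\mathcal E(J_{12})=0$. The other two come from applying $\Delta$ to $xg_{12}=g_{12}\,i_{12}(x)$ and to $g_{13}=v_{123}g_{12}g_{23}$. The twists are counital because $\epsilon(g_\gamma)=1$.

Finally, let $j_{12}$ and $u_{123}$ be the reductions of $i_{12}$ and $w_{123}$ modulo $\h\AM$. Then $u_{123}\in\m^2$. On $R$ and $L$, the map $j_{12}$ induces $\theta_{\gamma_2}\theta_{\gamma_1^{-1}\gamma_2}^{-1}\theta_{\gamma_1}^{-1}=\id$. Write (\ref{stack}) in terms of the $w_{123}$, using the Campbell--Hausdorff series of the bracket $\h^{-1}[-,-]$. Its reduction is the pair of relations in Theorem \ref{thB}. \qed

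\section{Example of coboundary Lie bialgebroids}

Let $\mathbf r\in\Lambda^2$ be such that $[\mathbf r,\mathbf r]$ is central for the bracket. Let $\Gamma$ be any group of automorphisms of $A$ which fix $[\mathbf r,\mathbf r]$. Then $\delta=[\mathbf r,-]$ and $f_\gamma=\theta_\gamma\mathbf r-\mathbf r$ define a $\Gamma$ Lie bialgebroid, because
\[
\delta f_\gamma+\tfrac12[f_\gamma,f_\gamma]=\tfrac12\big(\theta_\gamma[\mathbf r,\mathbf r]-[\mathbf r,\mathbf r]\big)=0 .
\]

For $A=TM$ and a Poisson bivector $\mathbf r$, one may take for $\Gamma$ the whole diffeomorphism group. This group preserves no connection when $\dim M>0$, and in general it moves the Poisson structure. Theorem \ref{thC} then quantizes a stack of formal symplectic groupoids.

Let $\mathfrak g$ be a simple Lie algebra with Cartan subalgebra $\mathfrak h$. A classical dynamical $r$-matrix on a domain $M\subset\mathfrak h^*$ gives such an element $\mathbf r$ on $A=TM\times\mathfrak g$ \cite[Example 4.1]{X1}. Being central, $[\mathbf r,\mathbf r]$ is a constant invariant element of $\wedge^3\mathfrak g$. If $M$ is stable under the Weyl group, we may therefore take for $\Gamma$ the covering $\widetilde W$ of the Weyl group, acting on both factors. Theorems \ref{thA}--\ref{thC} then give a dynamical counterpart of the example in \cite[Section 5]{HT}.

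\end{document}
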